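\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmma}[thm]{Lemma}
\newtheorem{ppsn}[thm]{Proposition}
\newtheorem{crlre}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}

\newcommand{\cla}{\mathcal{A}}
\newcommand{\cle}{\mathcal{E}}
\newcommand{\clf}{\mathcal{F}}
\newcommand{\clg}{\mathcal{G}}
\newcommand{\clh}{\mathcal{H}}
\newcommand{\clk}{\mathcal{K}}
\newcommand{\clm}{\mathcal{M}}
\newcommand{\clr}{\mathcal{R}}
\newcommand{\clw}{\mathcal{W}}
\newcommand{\bclw}{\overline{\mathcal{W}}}
\newcommand{\bbc}{\mathbb{C}}
\newcommand{\bbn}{\mathbb{N}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\ran}{ran}

\begin{document}

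\title{Growth of Dirac operators:\\ A converse to Connes' tracial obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a separable unital exact $C^*$-algebra has a spectral triple of subexponential growth if and only if it has an amenable trace, and that this fails without exactness. For simple exact algebras satisfying the UCT, we find the least growth of a Dirac operator in each $K$-homology class. It is exponential when there is no amenable trace. Otherwise the class has spectral dimension $0$ or $1$. In particular, on a simple nuclear UCT algebra with a trace, every $K$-homology class comes from a regular spectral triple that is $p$-summable for all $p>1$.
\end{abstract}
{\bf AMS Subject Classification No.:} 58B34, 46L87, 19K33, 46L05

\section{Introduction}

In noncommutative geometry, a geometric structure on a $C^*$-algebra $A$ is specified by a spectral triple $(\cla,\clh,D)$. The sign of $D$ determines a $K$-homology class, and the growth of the number of its eigenvalues in $[-t,t]$ determines a dimension. The basic existence problem is to decide which signs are compatible with which growth, the dense subalgebra $\cla$ being part of the data to be found.

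Connes \cite{co} showed that polynomial growth forces $A$ to have an amenable trace, and subexponential growth is already enough for this (see \cite{vo,gru}). In the other direction, existence has been established one family at a time. Christensen and Ivan \cite{ci} treat AF algebras. Skalski and Zacharias \cite{sz} build Dirac operators from block decompositions of quasidiagonal algebras. Deeley, Goffeng and Lorenzo \cite{dgl} have recently shown that every class on $C(X)\rtimes\Gamma$ has a finitely summable unbounded representative when $X$ is a finite complex and $\Gamma$ is finitely generated nilpotent. They ask what happens beyond groups of polynomial growth. Chakraborty and Pal \cite{cp} fix the representation and study the possible signs through a graph on the spectrum of $D$. For a class of representations of $C(SU_q(\ell+1))$, they find that a Dirac operator diagonal in the canonical basis has trivial sign.

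Here we use the same graph, with no basis prescribed, to prove a converse to Connes' theorem. An exact algebra with an amenable trace always has a spectral triple of subexponential growth (theorem~\ref{exact}). This needs neither simplicity nor the universal coefficient theorem (UCT), but it does need exactness (theorem~\ref{example}). On a simple quasidiagonal algebra, every $K$-homology class is represented by a triple that is $p$-summable for all $p>1$, and we identify the classes for which one can go below $1$ (theorem~\ref{qd}). With the quasidiagonality theorem of \cite{tww,ga}, this solves the existence problem for simple exact UCT algebras. The least growth in a class is arbitrarily slow, or linear up to an arbitrarily slow factor, or exponential (theorem~\ref{tri}).

Section~2 sets up the notion of growth of a representation. Section~3 shows that prescribing the sign costs at most one dimension, and section~4 turns a growth estimate in an irreducible representation into a Dirac operator. In sections~5 and~6 we obtain subexponential growth from a trace. Section~7 contains the non-exact example, and the last section puts the results together.

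\section{The graph of an operator and growth}

Throughout, $A$ is a separable unital $C^*$-algebra and a trace is a tracial state. Representations are unital and act on nonzero separable Hilbert spaces, and $\clk$ denotes the compact operators. A spectral triple consists of a representation $\pi$, not necessarily faithful, a dense $*$-subalgebra $\cla\subseteq A$, and a selfadjoint $D$ with compact resolvent. For $a\in\cla$, the operator $\pi(a)$ must preserve the domain of $D$ and have bounded commutator with it. We call such a $D$ a Dirac operator. The triple is \textbf{regular} if $\pi(a)$ and $[D,\pi(a)]$ lie in the domain of every power of $[|D|,\cdot\,]$.

Put $\nu_D(t)=\Tr\chi_{[-t,t]}(D)$. We call $D$ \textbf{$p$-summable} if $(1+D^2)^{-p/2}$ is of trace class. This implies $\nu_D(t)=o(t^p)$, and it follows from $\nu_D(t)=O(t^d)$ if $d<p$. We call $D$ \textbf{subexponential} if $\log\nu_D(t)=o(t)$, or equivalently if $\Tr e^{-s|D|}<\infty$ for all $s>0$.

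Let $D=\sum\lambda P_\lambda$ be any selfadjoint operator with compact resolvent. As in \cite{cp}, let $\clg_c$ be the graph in which two eigenvalues are joined when they differ by at most $c$. Say that a bounded operator $T$ has \textbf{width} at most $c$ if it is supported on $\clg_c$, that is, $P_\lambda TP_\mu=0$ for $|\lambda-\mu|>c$. The operators of finite width form a $*$-algebra $\clw(D)$, with norm closure $\bclw(D)$. Call $T$ a \textbf{finite matrix} if only finitely many $P_\lambda TP_\mu$ are nonzero. Finite matrices have finite width, so $\clk\subseteq\bclw(D)$. Also $\clw(D)\subseteq\clw(|D|)$.

\begin{lmma}\label{band}
(i) If $T\in\clw(D)$, then $T$ preserves the domain of $D$ and $[D,T]\in\clw(D)$.

(ii) If $\|[e^{itD},T]\|\to0$ as $t\to0$, then $T\in\bclw(D)$.
\end{lmma}
\begin{proof}
For a Schwartz function $k$, put $\hat k(x)=\int k(t)e^{itx}dt$ and $T_k=\int k(t)e^{itD}Te^{-itD}dt$. Then $P_\lambda T_kP_\mu=\hat k(\lambda-\mu)P_\lambda TP_\mu$. If $T$ has width at most $c$, take $\hat k(x)=x$ on $[-c,c]$. Then $[D,T]=T_k$ on the span of the eigenvectors, which is a core preserved by $T$. For (ii), take $\hat k$ compactly supported with $\hat k(0)=1$, replace $k(t)$ by $ck(ct)$, and let $c\to\infty$.
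\end{proof}

Thus if $\pi(\cla)\subseteq\clw(D)$ for a dense $*$-subalgebra $\cla$, we have a regular spectral triple. Conversely, every spectral triple satisfies $\pi(A)\subseteq\bclw(|D|)$.

\begin{dfn}
A \textbf{length operator} for a linear map $\phi:A\to B(\clh)$ is a positive operator $N$ with compact resolvent such that $\phi(A)\subseteq\bclw(N)$. Let $g:[0,\infty)\to[1,\infty)$ be nondecreasing. We say that $\phi$ has \textbf{growth} $O(g)$ if it has a length operator with $\nu_N=O(g)$. Subexponential growth is defined in the same way.
\end{dfn}

The letter $g$ will always denote such a function when used for growth. Write $\phi\sim\psi$ if there is a unitary $U$ such that $U\phi(a)U^*-\psi(a)$ is compact for all $a$. Growth $O(g)$ is preserved by $\sim$ and by finite direct sums. It is also preserved by compression to a subspace of finite codimension. Indeed, a unitary in $1+\clk$ carries such a subspace onto the orthogonal complement of finitely many eigenvectors of $N$.

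A Fredholm module $(\clh,\pi,F)$ will always have $F=F^*=F^3$ with finite dimensional kernel, and $[F,\pi(A)]\subseteq\clk$. In the even case $\clh=\clh_+\oplus\clh_-$, $\pi=\pi_+\oplus\pi_-$, and $F$ is odd. Every class in $K^*(A)$ has such a representative \cite[chapter~8]{hr}. The class of a spectral triple is that of $F=\sgn D$, where $\sgn0=0$.

A representation is \textbf{quasidiagonal} if there are finite rank projections $R_n\uparrow1$ with $\|[R_n,\pi(a)]\|\to0$ for all $a$. The algebra is quasidiagonal if it has a faithful representation of this kind. Call a Fredholm module quasidiagonal if the $R_n$ can be taken to commute with $F$ and the grading. Call a class quasidiagonal if it contains such a module. An odd quasidiagonal class pairs trivially with $K_1(A)$, since its Toeplitz operators are compact perturbations of direct sums of square matrices.

A trace $\tau$ is \textbf{amenable} if $\tau=\Omega\circ\pi$ for some representation $\pi$ and some state $\Omega$ of $B(\clh)$ vanishing on all commutators $[\pi(a),T]$. All traces on a nuclear algebra are amenable \cite[chapter~6]{bo}. The first part of the next lemma is the tracial obstruction of \cite{co,vo,gru}, in the form we need.

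\begin{lmma}\label{lower}
Let $(\cla,\clh,D)$ be a spectral triple.

(i) If $A$ has no amenable trace, then $\nu_D(t)\geq e^{\delta t}$ for some $\delta>0$ and all large $t$.

(ii) If $(\clh,\pi,\sgn D)$ is not quasidiagonal, then $\nu_D(t)\geq\delta t$ for some $\delta>0$ and all large $t$.
\end{lmma}
\begin{proof}
Fix a smooth $\psi\geq0$ supported in $(0,1)$ with integral $1$. For $s,L>0$, let $f$ be the even function with $f(0)=1$ and $f'(x)=-L^{-1}\psi((x-s)/L)$ for $x\geq0$. Put $e=f(D)$. Fourier inversion gives
\[
\|[e,\pi(a)]\|\leq CL^{-1}\|[D,\pi(a)]\|\qquad(a\in\cla),
\]
where $C$ depends only on $\psi$.

Suppose that for every $L$ there is an $s$ with $0<\nu_D(s+L)\leq2\nu_D(s)$. Then $\Tr e\leq2\Tr e^2$, so the state $\Omega_L(T)=\Tr(e^2T)/\Tr e^2$ satisfies $|\Omega_L([\pi(a),T])|\leq4\|T\|\,\|[e,\pi(a)]\|$. A limit point as $L\to\infty$ gives an amenable trace. So in case (i) there is an $L$ with $\nu_D(s+L)\geq2\nu_D(s)$ for all $s>0$.

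Next suppose that for every $L$ there are arbitrarily large $s$ with $\nu_D(s+L)=\nu_D(s)$. Then $e=\chi_{[-s,s]}(D)$, and these projections make the module quasidiagonal. So in case (ii) there is an $L$ with $\nu_D(s+L)\geq\nu_D(s)+1$ for all large $s$.
\end{proof}

\section{Representations and signs}

Call a representation \textbf{essential} if it is injective modulo $\clk$. We will use two standard results \cite[section~II.5]{da}.

\begin{itemize}
\item[(V)] \emph{Voiculescu's theorem.} Let $E\subseteq B(\clh)$ be a separable unital $C^*$-algebra and $\rho$ a representation of $E$ vanishing on $E\cap\clk$. Then $\mathrm{id}\oplus\rho\sim\mathrm{id}$. In particular $\pi\sim\pi'$ for any two essential representations of $A$.
\item[(G)] \emph{Glimm's lemma.} Let $\pi$ be essential and $\clh_0\subseteq\clh$ finite dimensional. Every unital completely positive (u.c.p.) map $A\to M_r$ is a pointwise limit of maps $V^*\pi(\cdot)V$, with $V:\bbc^r\to\clh_0^\perp$ isometric.
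\end{itemize}

The algebra $A$ is \textbf{primitive antiliminal} if it has an essential irreducible representation. All its faithful representations are then essential. Every infinite dimensional simple $A$ is of this kind.

Call a Fredholm module \textbf{irreducible} if $\pi$ is irreducible (odd case), or if $\pi_\pm$ are irreducible and inequivalent (even case). Call an even module \textbf{ample} if $\pi_\pm$ are essential. Call an odd module ample if $\pi$ is essential and, for each of the projections $P=\chi_{\{\pm1\}}(F)$, either $P$ has finite rank or $P\pi(\cdot)P$ is injective modulo $\clk$. Over an infinite dimensional simple algebra, every irreducible module is ample.

\begin{lmma}\label{reps}
Let $A$ be primitive antiliminal. Every class $x\in K^*(A)$ contains an irreducible ample module. If $A$ is quasidiagonal and $x$ is odd and quasidiagonal, this module can be taken quasidiagonal.
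\end{lmma}
\begin{proof}
Let $\rho$ be an essential irreducible representation. If $x$ is odd, take any representative and add the degenerate module $(\rho\oplus\rho,\,1\oplus-1)$. The sum is ample. By (V), its representation is a compact perturbation of an irreducible one. Passing to the latter does not change the Toeplitz extension, and so does not change the class. If $A$ is quasidiagonal, then so is $\rho$, by (V), and both steps preserve quasidiagonality.

For the even case we recall why there is a faithful irreducible $\rho'$ inequivalent to $\rho$. Let $(a_j)$ be dense in $A\setminus\{0\}$, and let $(\xi_j)$ be dense among the unit vectors of $\rho$, with vector states $\omega_j$. Consider the conditions $\|\pi_\omega(a_j)\|>\|a_j\|/2$ and $\|\omega-\omega_j\|>1$ on a pure state $\omega$. Each is weak$^*$ open, and dense by (G). The pure state space is a Baire space, so some $\omega$ satisfies all of them. Take $\rho'=\pi_\omega$.

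Describe an even module by an operator $T:\clh_+\to\clh_-$ that is a unitary intertwiner modulo $\clk$, and write $[T]$ for its class. The usual rotation gives $[T_2T_1]=[T_2]+[T_1]$. By (V), there is such an operator $W$ from $\rho$ to $\rho'$. Represent $x-[W]$ by some $T$. After adding the degenerate module on $\Pi=(\pi_+\oplus\pi_-\oplus\rho)^{\oplus\infty}$, we may assume $\pi_+=\pi_-=\Pi$. Use (V) again to get $U$ from $\rho$ to $\Pi$. Then $WU^*TU$ goes from $\rho$ to $\rho'$ and has class $x$. Finally, replace it by the partial isometry in its polar decomposition.
\end{proof}

A length operator for $\pi$ is \textbf{adapted} to a Fredholm module if it commutes with $F$ and the grading.

\begin{ppsn}\label{transfer}
Suppose some essential representation of $A$ has growth $O(g)$. Then every ample Fredholm module has an adapted length operator $N$, with $\nu_N(t)=O(g(t))$ in the even case and $\nu_N(t)=O(tg(t))$ in the odd case.
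\end{ppsn}
\begin{proof}
By (V), all essential representations have growth $O(g)$. In the even case, let $\phi$ be the compression of $\pi_+$ to $F^2\clh_+$. It has a length operator $N'$ with $\nu_{N'}=O(g)$. On $\ker F\oplus F^2\clh_+\oplus F^2\clh_-$ we have $\pi=0\oplus\phi\oplus F\phi(\cdot)F$ modulo $\clk$. So take $N=0\oplus N'\oplus FN'F$.

In the odd case, $\pi$ is modulo $\clk$ the direct sum of its compressions to the eigenspaces of $F$. It is therefore enough to show that $\phi=P\pi(\cdot)P$ has growth $O((1+t)g(t))$ when $P=\chi_{\{\pm1\}}(F)$ has infinite rank. Let $S\delta_n=\delta_{n+1}$ be the shift on $\ell^2(\bbn)$, and consider the Toeplitz operator of the Bott loop,
\[
U=1\otimes P+S\otimes P^\perp .
\]
This is an isometry with range $(\delta_0\otimes P\clh)\oplus\bigoplus_{n\geq1}(\delta_n\otimes\clh)$. So $U^*(1\otimes\pi(\cdot))U$ is unitarily equivalent to $\phi\oplus\pi^{\oplus\infty}$. Applying (V) to $E=\phi(A)+\clk$, for which $E/\clk\cong A$, we get $\phi\oplus\pi^{\oplus\infty}\sim\phi$.

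On the other hand, for $T=\pi(a)$,
\[
U^*(1\otimes T)U=1\otimes T+(S-1)\otimes PTP^\perp+(S^*-1)\otimes P^\perp TP,
\]
and $PTP^\perp$, $P^\perp TP$ are compact. Let $N_0$ be a length operator for $\pi$ with $\nu_{N_0}=O(g)$. Let $N_1$ equal $n+N_0$ on $\delta_n\otimes\clh$. Then all three terms lie in $\bclw(N_1)$, and $\nu_{N_1}(t)\leq(1+t)\nu_{N_0}(t)$.
\end{proof}

\begin{lmma}\label{slow}
Let $g(t)\to\infty$. A quasidiagonal representation has growth $O(g)$. A quasidiagonal Fredholm module has an adapted length operator with $\nu_N=O(g)$.
\end{lmma}
\begin{proof}
Pass to a subsequence so that $\sum_n\|[R_n,\pi(a)]\|<\infty$ for a dense set of $a$. Put $Q_n=R_n-R_{n-1}$, with $R_0=0$. For these $a$, the operator
\[
\pi(a)-\sum_nQ_n\pi(a)Q_n=\sum_n[\pi(a),Q_n]Q_n
\]
is compact. So $\sum\lambda_nQ_n$ is a length operator for any positive $\lambda_n\uparrow\infty$. Choose $\lambda_n$ with $g(\lambda_n)\geq\rk R_n$.
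\end{proof}

\section{From length operators to bounded commutators}

A length operator approximates elements of $\pi(A)$ by operators of finite width, but these need not belong to $\pi(A)$. Irreducibility lets us correct this. Blackadar and Kirchberg \cite{bk} use transitivity in a similar way, to make elements of $A$ commute exactly with a finite rank projection.

In this section $(\clh,\pi,F)$ is an irreducible Fredholm module. Put $\clm=\pi(A)''$. This is $B(\clh)$ in the odd case and $B(\clh_+)\oplus B(\clh_-)$ in the even case.

\begin{lmma}\label{correct}
Let $\Phi:\clm\to\clm$ be a weak$^*$ continuous linear idempotent with $\Phi(\pi(A))\subseteq\clk$. If $k\in\clm$ is compact and $\Phi(k)=k$, then $k=\Phi(\pi(b))$ for some $b\in A$ with $\|b\|\leq2\|k\|$.
\end{lmma}
\begin{proof}
By Kaplansky's density theorem, there is a net $(b_i)$ with $\|b_i\|\leq\|k\|$ and $\pi(b_i)\to k$ weak$^*$. The compact operators $\Phi(\pi(b_i))$ then converge to $k$ in the weak topology of the Banach space $\clk$. By Mazur's theorem, some convex combination $c_0$ of the $b_i$ satisfies $\|k-\Phi(\pi(c_0))\|\leq\|k\|/2$. This remainder is again compact and fixed by $\Phi$. Repeating the step gives $c_n$ with $\|c_n\|\leq2^{-n}\|k\|$, and we take $b=\sum c_n$.
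\end{proof}

\begin{ppsn}\label{straight}
Let $N$ be an adapted length operator, and let $0=t_0<t_1<\cdots$ with $t_{n+1}-t_n\to\infty$. Put
\[
Q_n=\chi_{[t_{n-1},t_n)}(N),\qquad D=F\sum_{n\geq1}nQ_n .
\]
Then $\cla=\{a\in A:\pi(a)\in\clw(D)\}$ is dense in $A$. Thus $D$ is a regular Dirac operator with sign $F$, and $\nu_D(n)\leq\nu_N(t_n)$ for all large $n$.
\end{ppsn}
\begin{proof}
Put $R_n=Q_1+\cdots+Q_n$. The kernel of $F$ lies in $R_n\clh$ for large $n$. This gives the bound on $\nu_D$, and shows that $N$ and $D$ have the same finite matrices. Define commuting weak$^*$ continuous idempotents on $\clm$ by
\[
E(T)=\sum_{|m-n|\leq1}Q_mTQ_n,\qquad\Psi(T)=\tfrac12(F^2TF^2+FTF),
\]
and put $\Phi=\mathrm{id}-\Psi E$. An operator $\Psi E(T)$ is block tridiagonal and commutes with $F$. So it has width at most $1$ with respect to $D$.

Since $t_{n+1}-t_n\to\infty$, the operator $T-E(T)$ is a finite matrix for $T\in\clw(N)$. As $\|E\|\leq3$, it is compact for $T\in\pi(A)$. For such $T$, the operator $T-\Psi(T)$ is compact too. Hence $\Phi(\pi(A))\subseteq\clk$.

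Take $a\in A$ and put $k=\Phi(\pi(a))$. The map $\Phi$ commutes with compression by $R_n$, so it fixes $k-R_nkR_n$. Lemma~\ref{correct} gives $b_n\to0$ with $\Phi(\pi(b_n))=k-R_nkR_n$. Then
\[
\pi(a-b_n)=\Psi E(\pi(a-b_n))+R_nkR_n\in\clw(D).\qedhere
\]
\end{proof}

\begin{crlre}\label{rates}
Let $N$ be an adapted length operator. If $\nu_N(t)=O(t^p)$ for all $p>d$, then $F$ is the sign of a regular Dirac operator that is $p$-summable for all $p>d$. If $N$ is subexponential, then $F$ is the sign of a regular subexponential Dirac operator.
\end{crlre}
\begin{proof}
In the first case take $t_n=n\log(n+1)$. In the second, put $\eps_n=\sup_{t\geq n}t^{-1}\log(2+\nu_N(t))$ and take $t_n-t_{n-1}=1+\eps_n^{-1/2}$. Then $n\leq t_n\leq n(1+\eps_n^{-1/2})$, so $\log\nu_N(t_n)\leq\eps_nt_n=o(n)$.
\end{proof}

\begin{crlre}\label{expo}
The operator $F$ is always the sign of a regular Dirac operator of at most exponential growth.
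\end{crlre}
\begin{proof}
We use the familiar filtration by word length. Take selfadjoint $a_j$ with dense span in $A$, and a total sequence $(\xi_j)$ in $\clh$. Let $\mathcal S$ be the finite dimensional unital $*$-algebra generated by $F$ and the grading. Put $X_0=0$ and
\[
X_n=\operatorname{span}\,\mathcal S\Big(X_{n-1}+\bbc\xi_n+\sum_{j=1}^n\pi(a_j)X_{n-j}\Big).
\]
Let $N=n$ on $X_n\ominus X_{n-1}$. Then $\pi(a_j)$ has width at most $j$, so $N$ is an adapted length operator. Its growth is at most exponential, because $\dim X_n\leq\dim\mathcal S\,(1+2\sum_{i<n}\dim X_i)$.

Apply proposition~\ref{straight} to get $D$ and $\cla$. Only finitely many edges of $\clg_c$ join eigenvalues of $D$ with different signs, so $[F,\pi(a)]$ has finite rank for $a\in\cla$. Now construct $N$ again, with $a_j\in\cla$, and with bases for the ranges of all the $[F,\pi(a_j)]$ included among the $\xi_j$. These skew-adjoint commutators are finite matrices for the new $N$. Hence $\pi(a_j)\in\clw(FN)$, and $FN$ is the required operator.
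\end{proof}

\section{Cutoff operators and their collars}

In this section and the next, $A\subseteq B(\clh)$ is irreducible and exact, $A\cap\clk=0$, and $\tau$ is a faithful amenable trace. Exactness means that the inclusion $A\to B(\clh)$ is a pointwise norm limit of compositions of u.c.p.\ maps $A\to M_r\to B(\clh)$.

By \cite[theorem~6.2.7]{bo}, there are u.c.p.\ maps $A\to M_{d_n}$ that are asymptotically multiplicative in the normalized Hilbert--Schmidt norm and whose normalized traces converge to $\tau$. Taking multiples, we may assume $d_n\to\infty$. By (G), we get projections $Q_n$ of rank $d_n$ with
\begin{equation}\label{folner}
\|[Q_n,a]\|_2^2=o(d_n),\qquad\Tr(Q_na)/d_n\to\tau(a)\qquad(a\in A).
\end{equation}
They can be taken orthogonal to any given finite dimensional subspace.

We first show that a fixed matrix model occurs in $Q_n\clh$ with positive density. The use of excision for this purpose is in the spirit of Popa \cite{po}.

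\begin{lmma}\label{density}
Let $\sigma:A\to M_r$ be u.c.p., $\clf\subseteq A$ finite and $\eps>0$. There is a $\kappa>0$ such that for all large $n$ there are a Hilbert space $Z_n$ with $\dim Z_n\geq\kappa d_n$ and an isometry $W_n:\bbc^r\otimes Z_n\to Q_n\clh$ satisfying
\[
\|W_n^*aW_n-\sigma(a)\otimes1\|\leq\eps\qquad(a\in\clf).
\]
\end{lmma}
\begin{proof}
Assume $1\in\clf$. By (G), we may suppose that $\sigma(a)_{kl}=\langle a\xi_l,\xi_k\rangle$ for orthonormal vectors $\xi_k$. By Kadison's transitivity theorem, $\xi_k=y_k\xi_1$ for some $y_k\in A$. Let $\delta>0$. The vector state of $\xi_1$ is pure, so it can be excised \cite{aap}. That is, there is a positive $h\in A$ of norm one with
\[
\|h(y_k^*ay_l-\sigma(a)_{kl})h\|\leq\delta\qquad(a\in\clf,\ 1\leq k,l\leq r).
\]
Consider the positive operator
\[
T_n=Q_n(1-h)^2Q_n+\sum_kQ_ny_k^*(1-Q_n)y_kQ_n
\]
on $Q_n\clh$. By (\ref{folner}), its normalized moments converge to the moments of $(1-h)^2$ under $\tau$. The spectrum of $(1-h)^2$ contains $0$ and $\tau$ is faithful, so the limiting distribution gives $[0,\delta^2)$ a positive mass $2\kappa$. Hence the spectral subspace $Z_n$ of $T_n$ for $[0,\delta^2)$ eventually has dimension at least $\kappa d_n$.

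On $Z_n$, the operators $1-h$ and $(1-Q_n)y_k$ have norm at most $\delta$. Define $Y:\bbc^r\otimes Z_n\to Q_n\clh$ by $Y(\zeta_1,\ldots,\zeta_r)=\sum_kQ_ny_k\zeta_k$. Comparing matrix entries gives
\[
\|Y^*aY-\sigma(a)\otimes1\|\leq C\delta\qquad(a\in\clf),
\]
where $C$ depends only on $\clf$, $r$ and the $y_k$. In particular $\|Y^*Y-1\|\leq C\delta$. If $\delta$ was chosen small enough, $W_n=Y(Y^*Y)^{-1/2}$ has the required property.
\end{proof}

A \textbf{cutoff} will mean a finite rank operator $e$ with $0\leq e\leq1$. Put $\hat e=(e-e^2)^{1/2}$. We call $\ker(1-e)$ the \textbf{interior} of $e$, and $\ran\hat e$ its \textbf{collar}. The next result gives a cutoff whose interior contains many copies of its own collar.

\begin{ppsn}\label{collar}
Let $\clf\subseteq A$ be a finite set of selfadjoint contractions, $\clh_0\subseteq\clh$ a finite dimensional subspace, $\eta>0$ and $\ell\geq1$. There is a cutoff $e$, with collar $C$ and with interior containing $\clh_0$, and an isometry
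\[
V:C\otimes\bbc^\ell\to\ker(1-e)\ominus\clh_0,
\]
such that the operator $G=V(\hat e\otimes1):\clh\otimes\bbc^\ell\to\clh$ satisfies
\[
\|[e,a]\|\leq\eta,\qquad\|[\hat e,a]\|\leq\eta,\qquad\|aG-G(a\otimes1)\|\leq\eta\qquad(a\in\clf).
\]
\end{ppsn}
\begin{proof}
Take $\eps>0$ with $6\eps+\eps^2\leq\eta^2$, and put $\clf'=\{1,a,a^2:a\in\clf\}$. Exactness and Stinespring's theorem give a u.c.p.\ map $\sigma:A\to M_r$, a Hilbert space $\cle$ and an isometry $V_0:\clh\to\bbc^r\otimes\cle$ with
\[
\|V_0^*(\sigma(b)\otimes1)V_0-b\|\leq\eps\qquad(b\in\clf').
\]
Take the $Q_n$ orthogonal to $\clh_0$, and apply lemma~\ref{density} to $\sigma$, $\clf'$ and $\eps$. Note that $r$ and $\kappa$ do not depend on $n$.

\emph{A thin collar.} Let $P$ be the projection onto $X_0=Q_n\clh\oplus\clh_0$. For $a\in\clf$ we have $\|(1-P)aP\|_2^2=o(d_n)$. Remove from this corner the part with small singular values, and remove its adjoint from the opposite corner. This gives a selfadjoint $a'\in B(\clh)$ with
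\[
\|a-a'\|=o(1),\qquad\rk\,(1-P)a'P=o(d_n).
\]
Put $X_{i+1}=X_i+\sum_{a\in\clf}a'X_i$. Then $\dim(X_1/X_0)=o(d_n)$ and $\dim(X_{i+1}/X_i)\leq|\clf|\dim(X_i/X_{i-1})$.

Let $e$ be the average of the projections onto $X_0,\ldots,X_{L-1}$. Each $a'$ is block tridiagonal for this flag, so $\|[e,a']\|\leq2\|a'\|/L$. By polynomial approximation of $(s-s^2)^{1/2}$, we can fix $L$ so that $\|[e,a]\|\leq\eps$ and $\|[\hat e,a]\|\leq\eps$ for all $a\in\clf$ and all large $n$. The interior of $e$ is $X_0$. Its collar $C=X_{L-1}\ominus X_0$ has dimension $o(d_n)$.

\emph{Copies of the collar.} We have $V_0C\subseteq\bbc^r\otimes\cle_0$ for a subspace $\cle_0$ of dimension at most $r\dim C$. For large $n$ there is therefore an isometry $\iota:\cle_0\otimes\bbc^\ell\to Z_n$. Put $V=W_n(1\otimes\iota)(V_0|_C\otimes1)$. Then
\[
\|G^*bG-\hat eb\hat e\otimes1\|\leq2\eps\qquad(b\in\clf').
\]
Let $X=aG-G(a\otimes1)$, and apply this estimate to each of the four terms of $X^*X$. The term with $b=1$ has no error, since $V$ is an isometry. So $X^*X$ is within $6\eps$ of $[a,\hat e]^*[a,\hat e]\otimes1$, and $\|X\|^2\leq6\eps+\eps^2\leq\eta^2$.
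\end{proof}

\section{Subexponential growth from a trace}

We now build a length operator on infinitely many copies of $\clh$. It has to rise by a large amount across each collar, while its eigenvalues may move only by a bounded amount. The copies of the collar make this possible. We move eigenvalues by at most $1$ and permute them among the copies. The gradual permutation is a form of Berg's technique \cite{be}. Using spare room measured by a trace is also central to \cite{tww}, but no $KK$-theory is needed here.

Let $(a_j)$ be dense in the selfadjoint part of the unit ball of $A$, and let $(\xi_j)$ be an orthonormal basis of $\clh$. Start with $e_0=0$. For $j\geq1$, apply proposition~\ref{collar} with
\[
\clf=\{a_1,\ldots,a_j\},\quad\clh_0=\ran e_{j-1}+\bbc\xi_j,\quad\eta=2^{-j},\quad\ell=j.
\]
Call the resulting cutoff $e_j$ and its collar $C_j$. Put $f_j=1-e_j$ and $\clh_j=\ran e_j\ominus\ran e_{j-1}$, so that $\clh=\bigoplus_{j\geq1}\clh_j$. Counting $C_j$ itself as the zeroth copy, we get an isometry $V_j:C_j\otimes\bbc^{j+1}\to\clh_j$. With $G_j=V_j(\hat e_j\otimes1)$, we have
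\begin{equation}\label{errors}
\|[f_j,a_i]\|\leq2^{-j},\qquad\|a_iG_j-G_j(a_i\otimes1)\|\leq2^{1-j}\qquad(i\leq j).
\end{equation}

Choose integers $L_1<L_2<\cdots$ with $L_j\geq\rk e_j$. Put $m(n)=0$ for $n<L_1$, $m(L_1)=1$, and
\[
m(n+1)=\lceil(1+1/j)\,m(n)\rceil\qquad(L_j\leq n<L_{j+1}).
\]
Then $m(n)\to\infty$ and $m(n+1)/m(n)\to1$, so $\log m(n)=o(n)$. Let $\beta$ be a positive operator with integer spectrum on a Hilbert space $\cle$, such that $\nu_\beta(n)=m(n)$. Put $\beta_j=\max(\beta,L_j)$. On $\bbc^{j+1}\otimes\cle$ consider
\[
\Lambda_j=\beta_j\oplus\beta_j^{\oplus j},\qquad\Lambda_j'=\beta_{j+1}\oplus\beta_j^{\oplus j}.
\]
These two operators have the same finite dimensional spectral subspace $\cle_j$ for $[0,L_{j+1}]$, and they agree on its complement.

\begin{lmma}\label{match}
There are a projection $Z_j$ commuting with $\Lambda_j$ and a selfadjoint $Y_j$ with $\|Y_j\|\leq4$, both supported on $\cle_j$, such that $\Lambda_j'=e^{iY_j}(\Lambda_j+Z_j)e^{-iY_j}$.
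\end{lmma}
\begin{proof}
List the eigenvalues of $\Lambda_j$ and $\Lambda_j'$ on $\cle_j$ in increasing order, with multiplicity, as $(\lambda_k)$ and $(\lambda_k')$. They are integers with $L_j\leq\lambda_k\leq\lambda_k'\leq L_{j+1}$. For $L_j\leq n<L_{j+1}$,
\[
\nu_{\Lambda_j'}(n+1)\geq j\,m(n+1)\geq(j+1)\,m(n)=\nu_{\Lambda_j}(n).
\]
Hence $\lambda_k'-\lambda_k\in\{0,1\}$. Let $Z_j$ multiply the $k$th eigenvector of $\Lambda_j$ by this number. Then $\Lambda_j+Z_j$ and $\Lambda_j'$ are conjugate by a unitary of $\cle_j$. Take $iY_j$ to be its principal logarithm.
\end{proof}

Thus $\Theta_j(s)=e^{isY_j}(\Lambda_j+sZ_j)e^{-isY_j}$, $0\leq s\leq1$, is a path from $\Lambda_j$ to $\Lambda_j'$. Define $N$ on $\clh\otimes\cle$ as follows. On $(\clh_j\ominus\ran V_j)\otimes\cle$, put $N=1\otimes\beta_j$. Identify $\ran V_j\otimes\cle$ with $C_j\otimes(\bbc^{j+1}\otimes\cle)$, and there put
\[
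N=\sum_s\chi_{\{s\}}(f_j)\otimes\Theta_j(s),
\]
where $s$ runs over the eigenvalues of $f_j$ on $C_j$.

\begin{lmma}\label{count}
The operator $N$ is positive and has compact resolvent, and $\nu_N(n)\leq n\,m(n)$.
\end{lmma}
\begin{proof}
Each $\Theta_j(s)$ is conjugate to an operator that dominates $\Lambda_j$. So the part of $N$ on $\clh_j\otimes\cle$ has no eigenvalue below $L_j$, and at most $m(n)\dim\clh_j$ eigenvalues in $[0,n]$. For $L_j\leq n<L_{j+1}$ this gives $\nu_N(n)\leq m(n)\rk e_j\leq n\,m(n)$.
\end{proof}

\begin{lmma}\label{cont}
For every $a\in A$, $\|[e^{itN},a\otimes1]\|\to0$ as $t\to0$.
\end{lmma}
\begin{proof}
Let $|t|\leq1$. Fix $j$ for the moment and expand in powers of $s$:
\[
w(s):=e^{it\Theta_j(s)}=e^{isY_j}e^{it\Lambda_j}e^{istZ_j}e^{-isY_j}=\sum_{k\geq0}c_ks^k,\qquad\|c_k\|\leq9^k/k!.
\]
The bound does not depend on $j$ or $t$. With $p_k(s)=1+s+\cdots+s^{k-2}$, we have
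\begin{equation}\label{interp}
w(s)-(1-s)w(0)-sw(1)=-s(1-s)\sum_{k\geq2}p_k(s)c_k.
\end{equation}
Put
\[
\Delta_j(t)=f_j\otimes(e^{it\beta_{j+1}}-e^{it\beta_j})-\sum_{k\geq2}(G_j\otimes1)(p_k(f_j)\otimes c_k)(G_j\otimes1)^*.
\]
The operator $f_j$ is $0$ on $\clh_i$ for $i<j$ and $1$ on $\clh_i$ for $i>j$. Within $\clh_j$, it is supported on the zeroth copy of the collar. Also $\hat e_j^{\,2}=f_j(1-f_j)$. So (\ref{interp}) shows that $1\otimes e^{it\beta_1}+\sum_{j\leq J}\Delta_j(t)$ equals $e^{itN}$ on $\ran e_J\otimes\cle$, and equals $1\otimes e^{it\beta_{J+1}}$ on the complement. Hence, in the strong topology,
\[
e^{itN}=1\otimes e^{it\beta_1}+\sum_{j\geq1}\Delta_j(t).
\]

It is enough to treat $a=a_i$. The first term commutes with $a\otimes1$. For $j\geq i$, we have $\|p_k(f_j)\|\leq k$ and $\|[p_k(f_j),a]\|\leq k^22^{-j}$. Then (\ref{errors}) gives
\[
\|[\Delta_j(t),a\otimes1]\|\leq2^{-j}\Big(2+\sum_{k\geq2}(4k+k^2)\frac{9^k}{k!}\Big).
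\]
For each fixed $j$, the operators $\beta_{j+1}-\beta_j$ and $\Theta_j(s)-\Lambda_j$ are bounded, uniformly in $s$. By the left side of (\ref{interp}), it follows that $\|\Delta_j(t)\|\to0$ as $t\to0$. Dominated convergence for the sum over $j$ completes the proof.
\end{proof}

By lemma~\ref{band}, $N$ is a length operator for the essential representation $a\mapsto a\otimes1$. Lemma~\ref{count} and (V) now give the following.

\begin{ppsn}\label{subexp}
Let $A$ be exact and primitive antiliminal, with a faithful amenable trace. Then every faithful representation of $A$ has subexponential growth.
\end{ppsn}

\section{A non-exact example}

Let $\clr$ be the hyperfinite II$_1$ factor and $\tau$ its trace. Since $\clr$ is injective, $\tau$ is amenable on every unital $C^*$-subalgebra. We will find a finite subset of $\clr$ that forces exponential growth. By lemma~\ref{slow}, this is a quantitative form of Ozawa's recent theorem that $\clr$ is not quasidiagonal \cite{oz}. The use of Kazhdan projections in tensor products goes back to Wassermann \cite{wa}; see also Moradi \cite{mo}.

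For $k\geq1$, choose a prime $p_k$ with $2^k<p_k<2^{k+1}$. The group $SL_3(\bbz)$ acts doubly transitively on the projective plane over $\mathbb F_{p_k}$. So it has an irreducible unitary representation $\sigma_k$ of dimension $n_k=p_k^2+p_k$. Note that $4^k<n_k<4^{k+1}$.

Choose projections $z_k\in\clr$ with sum $1$ and with $\tau(z_k)$ proportional to $n_k5^{-k}$. Choose $n_k\times n_k$ matrix units $(f^k_{ij})$ with $\sum_if^k_{ii}=z_k$. Since $\tau(f^k_{11})=5\tau(f^{k+1}_{11})$, there are partial isometries $v_{k,1},\ldots,v_{k,5}\in\clr$ with
\[
\sum_lv_{k,l}^*v_{k,l}=f^k_{11},\qquad v_{k,l}v_{k,l}^*=f^{k+1}_{11}.
\]
Define unitaries $u_\gamma$, $\gamma\in SL_3(\bbz)$, and partial isometries $v_1,\ldots,v_5$ by the strongly convergent sums
\[
u_\gamma=\sum_k\sum_{i,j}\sigma_k(\gamma)_{ij}f^k_{ij},\qquad v_l=\sum_k\sum_{i\leq n_k}f^{k+1}_{i1}v_{k,l}f^k_{1i}.
\]

\begin{lmma}\label{force}
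Let $A\subseteq\clr$ contain the $u_\gamma$ and the $v_l$. If $N$ is a length operator for a faithful representation of $A$, then $\nu_N$ grows at least exponentially.
\end{lmma}
\begin{proof}
Let $x_k$ be the column with entries $n_k^{-1/2}f^k_{i1}$, $1\leq i\leq n_k$. Then $x_k^*x_k=f^k_{11}$. By Schur's lemma, $P_k=x_kx_k^*$ is the projection onto the invariant vectors of $u\otimes\bar\sigma_k$. By Kazhdan's property (T), there are a finite symmetric set $S\ni1$ and a $\theta<1$ such that for all $k$ and $m$,
\begin{equation}\label{gap}
\Big\|\Big(\frac1{|S|}\sum_{\gamma\in S}u_\gamma\otimes\bar\sigma_k(\gamma)\Big)^m-P_k\Big\|\leq\theta^m.
\end{equation}
In particular $P_k\in A\otimes M_{n_k}$. Let $\iota_k:\bbc^{n_k}\to\bbc^{n_{k+1}}$ be the standard inclusion, and put
\[
W_{k,l}=P_{k+1}(v_l\otimes\iota_k)P_k=(n_k/n_{k+1})^{1/2}\,x_{k+1}v_{k,l}x_k^*.
\]
Then $\sum_lW_{k,l}^*W_{k,l}=(n_k/n_{k+1})P_k\geq P_k/16$.

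Now work in the given representation, and write $E_s=\chi_{[0,s]}(N)\otimes1$. By (\ref{gap}), $W_{k,l}$ is within $2\theta^m$ of a convex combination of operators $u_\gamma v_lu_{\gamma'}\otimes y$, where $\gamma,\gamma'\in S^m$ and $\|y\|\leq1$. For fixed $m$, only finitely many elements of $A$ occur here, and they lie in $\bclw(N)$. So there is a $c$ such that
\[
\|(1-E_{s+c})W_{k,l}E_s\|\leq1/40\qquad\text{for all }k,l,s.
\]

Suppose $\|P_kE_s\|\geq1/2$. Take a unit vector $\xi=E_s\xi$ with $\|P_k\xi\|\geq1/2$. For some $l$, the vector $\zeta=W_{k,l}\xi$ has $\|\zeta\|^2\geq1/320$, so $\|\zeta\|>1/20$. It lies in the range of $P_{k+1}$, and $\|(1-E_{s+c})\zeta\|\leq\|\zeta\|/2$. Hence $\|P_{k+1}E_{s+c}\|\geq1/2$.

Since $P_1\neq0$, we can start this induction at some $s_1$. For $s=s_1+(k-1)c$ we obtain
\[
\tfrac14\leq\Tr(E_sP_kE_s)=n_k^{-1}\Tr\big(\chi_{[0,s]}(N)z_k\big)\leq4^{-k}\nu_N(s).\qedhere
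\]
\end{proof}

The $C^*$-algebra $\clr$ is simple, so any countable subset of it lies in a separable simple unital $C^*$-subalgebra \cite[II.8.5]{bl}. Applying the lemma to such a subalgebra, with $N=|D|$, we get the following theorem.

\begin{thm}\label{example}
There is a separable simple unital $C^*$-algebra with an amenable trace on which every spectral triple has at least exponential growth.
\end{thm}

\section{Characterization of signs and growth}

We begin with the signs that can occur in a fixed irreducible representation.

\begin{thm}\label{signs}
Let $A$ be simple and infinite dimensional, and let $\pi$ be an irreducible representation on $\clh$. A selfadjoint unitary $F$ on $\clh$ is the sign of a Dirac operator if and only if $[F,\pi(A)]\subseteq\clk$. In that case the operator can be chosen regular and
\begin{enumerate}
\item subexponential, if $A$ has any subexponential spectral triple;
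\item $p$-summable for all $p>d+1$, if $A$ has any $d$-summable spectral triple;
\item $p$-summable for all $p>1$, if $A$ is quasidiagonal.
\end{enumerate}
\end{thm}
\begin{proof}
The condition is necessary because the sign of a Dirac operator defines a Fredholm module. It is sufficient by corollary~\ref{expo}. In the first two cases, the absolute value of the given operator is a length operator for an essential representation. In the third, lemma~\ref{slow} provides one of logarithmic growth. Now apply proposition~\ref{transfer} and corollary~\ref{rates}.
\end{proof}

\begin{thm}\label{qd}
Let $A$ be quasidiagonal and primitive antiliminal. Let $x\in K^*(A)$, and let $g(t)\to\infty$.
\begin{enumerate}
\item If $x$ is even or quasidiagonal, it is represented by a faithful regular spectral triple with $\nu_D(t)=O(g(t))$.
\item Otherwise it is represented by one with $\nu_D(t)=O(tg(t))$, and every spectral triple representing $x$ has $\liminf\nu_D(t)/t>0$.
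\end{enumerate}
\end{thm}
\begin{proof}
Put $g_0(t)=g(\sqrt t)^{1/2}$, and take the module given by lemma~\ref{reps}. By lemma~\ref{slow} and proposition~\ref{transfer}, it has an adapted length operator with $\nu_N(t)=O(g_0(t))$ in the first case and $\nu_N(t)=O(tg_0(t))$ in the second. Apply proposition~\ref{straight} with $t_n-t_{n-1}=\min(n,g(n)^{1/2})$. Then $t_n\leq n\,g(n)^{1/2}$ and $g_0(t_n)\leq g_0(n^2)=g(n)^{1/2}$, which gives the upper bounds. The lower bound is lemma~\ref{lower}(ii).
\end{proof}

\begin{thm}\label{exact}
A separable unital exact $C^*$-algebra $A$ has a spectral triple with $\Tr e^{-s|D|}<\infty$ for all $s>0$ if and only if it has an amenable trace. If $A$ is also primitive antiliminal and has a faithful amenable trace, then every class in $K^*(A)$ is represented by a faithful regular triple of this kind.
\end{thm}
\begin{proof}
The second statement follows from proposition~\ref{subexp}, lemma~\ref{reps}, proposition~\ref{transfer} and corollary~\ref{rates}. In the first, necessity is lemma~\ref{lower}(i).

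For sufficiency we use three known facts. The amenable traces form a closed face of the trace simplex \cite[section~3.5]{br}. An amenable trace $\tau$ on an exact algebra has $\pi_\tau(A)''$ hyperfinite \cite[sections~3.2 and~4.3]{br}. Quotients of exact algebras are exact \cite[section~9.4]{bo}. So we can choose $\tau$ such that $\pi_\tau(A)''$ is a hyperfinite finite factor. Then $B=\pi_\tau(A)$ is exact and has a faithful amenable trace.

Being weakly dense in a factor, $B$ is prime. As it is separable, it has a faithful irreducible representation. If this representation is essential, the second statement gives a triple on $B$, and hence on $A$. If not, its image contains all compact operators, and the faithful trace forces it to be finite dimensional. In that case take infinitely many copies, with $D=n$ on the $n$th copy.
\end{proof}

The \textbf{spectral dimension} of a $K$-homology class is the infimum of those $p$ for which it contains a $p$-summable spectral triple. We can now compute it.

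\begin{thm}\label{tri}
Let $A$ be a separable, unital, simple, infinite dimensional, exact $C^*$-algebra satisfying the UCT. Then $A$ has a finitely summable spectral triple if and only if it has an amenable trace. More precisely, for each $x\in K^*(A)$ exactly one of the following holds.
\begin{enumerate}
\item $A$ has an amenable trace, and $x$ is even or quasidiagonal. Then $x$ has regular representatives of arbitrarily slow growth, and its spectral dimension is $0$.
\item $A$ has an amenable trace, and $x$ is odd and not quasidiagonal. Then $x$ has a regular representative that is $p$-summable for all $p>1$, and no $1$-summable one. Its spectral dimension is $1$.
\item $A$ has no amenable trace. Then $x$ has a regular representative of exponential growth, and every representative grows at least exponentially.
\end{enumerate}
An odd class that pairs nontrivially with $K_1(A)$ is never in case 1.
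\end{thm}
\begin{proof}
A separable exact algebra that satisfies the UCT and has a faithful amenable trace is quasidiagonal. This is Gabe's extension \cite{ga} of the theorem of Tikuisis, White and Winter \cite{tww}. Traces on a simple algebra are faithful, so the first two cases follow from theorem~\ref{qd}. The third follows from lemma~\ref{reps}, corollary~\ref{expo} and lemma~\ref{lower}(i). The last assertion was noted in section~2.
\end{proof}

\begin{crlre}
Let $\Gamma$ be a countably infinite amenable group. On each of the following algebras, every $K$-homology class is represented by a faithful regular spectral triple that is $p$-summable for all $p>1$:
\begin{enumerate}
\item $C(X)\rtimes\Gamma$, for a minimal topologically free action on a compact metrizable space $X$;
\item $C^*_r(\Gamma)$, if all nontrivial conjugacy classes of $\Gamma$ are infinite.
\end{enumerate}
\end{crlre}
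\begin{proof}
Both algebras are nuclear, have a faithful trace, and satisfy the UCT \cite{tu}. So they are quasidiagonal \cite{tww}. The first is simple \cite{as}. The second is weakly dense in a II$_1$ factor, so it is primitive antiliminal by the argument in the proof of theorem~\ref{exact}. Now apply theorem~\ref{qd}.
\end{proof}

The first part answers the question of \cite{dgl} for these actions, with no restriction on the growth of $\Gamma$ or the dimension of $X$. For groups with infinite conjugacy classes, the second part is the converse of Connes' result \cite{co} that $C^*_r(\Gamma)$ has no finitely summable spectral triple when $\Gamma$ is not amenable.

\begin{rmrk}
The dense subalgebra in these results comes from proposition~\ref{straight}. It need not contain a prescribed one, such as the group algebra. Also, some hypothesis like primitivity is needed in theorem~\ref{qd}, since there are commutative algebras with classes that are not finitely summable \cite{gm}. In particular, that theorem does not cover the type I algebras studied in \cite{cp}.
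\end{rmrk}

\begin{rmrk}
The UCT enters theorem~\ref{tri} only through quasidiagonality. Lin \cite{lin} has announced that separable simple unital stably finite nuclear algebras are quasidiagonal without it. Granting that result, which we have not used, theorem~\ref{tri} holds for all separable simple unital nuclear algebras of infinite dimension. For general exact algebras, we do not know whether subexponential growth in theorem~\ref{exact} can be improved to finite summability.
\end{rmrk}

\begin{thebibliography}{99}
\bibitem{aap} C. A. Akemann, J. Anderson and G. K. Pedersen, Excising states of $C^*$-algebras, \emph{Canad. J. Math.} 38 (1986).
\bibitem{as} R. J. Archbold and J. S. Spielberg, Topologically free actions and ideals in discrete $C^*$-dynamical systems, \emph{Proc. Edinburgh Math. Soc.} 37 (1994).
\bibitem{be} I. D. Berg, On approximation of normal operators by weighted shifts, \emph{Michigan Math. J.} 21 (1974).
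\bibitem{bl} B. Blackadar, \emph{Operator Algebras}, Springer, 2006.
\bibitem{bk} B. Blackadar and E. Kirchberg, Inner quasidiagonality and strong NF algebras, \emph{Pacific J. Math.} 198 (2001).
\bibitem{br} N. P. Brown, Invariant means and finite representation theory of $C^*$-algebras, \emph{Mem. Amer. Math. Soc.} 184 (2006), no.~865.
\bibitem{bo} N. P. Brown and N. Ozawa, \emph{$C^*$-algebras and Finite-Dimensional Approximations}, Amer. Math. Soc., 2008.
\bibitem{cp} P. S. Chakraborty and A. Pal, Characterization of spectral triples: A combinatorial approach, arXiv preprint, 2003.
\bibitem{ci} E. Christensen and C. Ivan, Spectral triples for AF $C^*$-algebras and metrics on the Cantor set, \emph{J. Operator Theory} 56 (2006).
\bibitem{co} A. Connes, Compact metric spaces, Fredholm modules, and hyperfiniteness, \emph{Ergodic Theory Dynam. Systems} 9 (1989).
\bibitem{da} K. R. Davidson, \emph{$C^*$-algebras by Example}, Amer. Math. Soc., 1996.
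\bibitem{dgl} R. J. Deeley, M. Goffeng and L. Lorenzo, Finite-summability in the noncommutative geometry of crossed products, arXiv:2611.19583.
\bibitem{ga} J. Gabe, Quasidiagonal traces on exact $C^*$-algebras, \emph{J. Funct. Anal.} 272 (2017).
\bibitem{gm} M. Goffeng and B. Mesland, Spectral triples and finite summability on Cuntz--Krieger algebras, \emph{Doc. Math.} 20 (2015).
\bibitem{gru} M. Goffeng, A. Rennie and A. Usachev, Constructing KMS states from infinite-dimensional spectral triples, \emph{J. Geom. Phys.} 143 (2019).
\bibitem{hr} N. Higson and J. Roe, \emph{Analytic $K$-homology}, Oxford University Press, 2000.
\bibitem{lin} H. Lin, $C^*$-algebras of essentially tracially rank one, arXiv:2610.14711.
\bibitem{mo} M. Moradi, Quasidiagonal traces need not form a face, arXiv:2609.18793.
\bibitem{oz} N. Ozawa, The hyperfinite II$_1$ factor is not quasidiagonal, arXiv:2609.08892.
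\bibitem{po} S. Popa, On local finite-dimensional approximation of $C^*$-algebras, \emph{Pacific J. Math.} 181 (1997).
\bibitem{sz} A. Skalski and J. Zacharias, A note on spectral triples and quasidiagonality, \emph{Expo. Math.} 27 (2009).
\bibitem{tww} A. Tikuisis, S. White and W. Winter, Quasidiagonality of nuclear $C^*$-algebras, \emph{Ann. of Math.} 185 (2017).
\bibitem{tu} J.-L. Tu, La conjecture de Baum--Connes pour les feuilletages moyennables, \emph{$K$-Theory} 17 (1999).
\bibitem{vo} D. Voiculescu, On the existence of quasicentral approximate units relative to normed ideals. Part I, \emph{J. Funct. Anal.} 91 (1990).
\bibitem{wa} S. Wassermann, $C^*$-algebras associated with groups with Kazhdan's property T, \emph{Ann. of Math.} 134 (1991).
\end{thebibliography}

\end{document}
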